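\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\title{Classifying infinitely many small exotic Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a hyperbolic contact 3-manifold whose Stein fillings can be listed completely and form an infinite exotic family. Their diffeomorphism types are in bijection with $\Z^2$, and they are all homeomorphic and simply connected, with $b_2=1$. For a second contact 3-manifold the complete list is in bijection with $\Z$. It consists of rational homology balls, each with a single 1-handle and a single 2-handle, which fall into finitely many homeomorphism types.
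\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
A basic problem about a contact 3-manifold is to list its Stein fillings up to diffeomorphism. It has been solved, for instance, for the 3-sphere \cite{E2}, for lens spaces \cite{Mc,Li,ER,CL} and for the 3-torus \cite{We}. In these cases the list is finite. In general it can contain an infinite exotic family, that is, infinitely many manifolds which are homeomorphic and pairwise non-diffeomorphic. The first examples are due to Akhmedov, Etnyre, Mark and Smith \cite{AEMS}. Akbulut and Yasui \cite{AY} sought small examples with simple handle decompositions, and found simply connected ones with $b_2=2$. Yasui \cite{Y} generalized these, and Akbulut, Akhmedov, Park and Y{\i}ld{\i}z \cite{AAPY} have recently given contractible examples. These constructions do not tell us what other fillings the contact manifold has.\smallskip

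In this paper we solve the classification problem for contact manifolds which have infinitely many exotic fillings. As far as we know, this has not been done before in any example. The classification covers all exact fillings (Liouville domains), and so in particular all Stein fillings.

\begin{theorem}\label{thm:torus}
There are a closed hyperbolic contact $3$-manifold $(Y,\xi)$ and Stein fillings $W_v$ $(v\in\Z^2)$ of it with the following properties.\smallskip\\
$(1)$ Every exact filling of $(Y,\xi)$ is diffeomorphic to $W_v$ for exactly one $v$.\smallskip\\
$(2)$ The $W_v$ are simply connected, have $b_2=1$, and are all homeomorphic.
\end{theorem}

The second theorem gives a complete list in which every member has $b_2=0$ and only one 2-handle. An exotic family of 2-handlebodies cannot have fewer 2-handles, since a connected oriented 1-handlebody is determined by its first Betti number. Exotic pairs with one 2-handle go back to Akbulut \cite{A}, and contractible pairs were found by Hayden, Mark and Piccirillo \cite{HMP}.

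\begin{theorem}\label{thm:klein}
There are a hyperbolic rational homology $3$-sphere $Y$, a contact structure $\xi$ on it, and Stein fillings $W_v$ $(v\in\Z)$ of $(Y,\xi)$ with the following properties.\smallskip\\
$(1)$ Every exact filling of $(Y,\xi)$ is diffeomorphic to $W_v$ for exactly one $v$.\smallskip\\
$(2)$ Each $W_v$ is a rational homology ball with fundamental group $\Z/4$, and is diffeomorphic to $S^1\times D^3$ with a single $2$-handle attached.\smallskip\\
$(3)$ The $W_v$ fall into finitely many homeomorphism types.\smallskip\\
In particular, there is an infinite exotic family of rational homology balls with one $0$-handle, one $1$-handle and one $2$-handle, all Stein fillings of one contact manifold.
\end{theorem}

Our starting point is the second construction of \cite{AY}, in which the cotangent disk bundle of a torus is reglued by contactomorphisms of its boundary. This is Luttinger surgery \cite{Lu,EP}. For Theorem~\ref{thm:klein} we replace the torus by a Klein bottle, which carries no rational second homology. Surgery on Lagrangian Klein bottles was used for a different purpose by Nemirovski \cite{N}. We attach the remaining 2-handles along knots which have been stabilized with both signs, and these stabilizations serve two purposes. By a theorem of Christian and Menke \cite{CM}, they force the handles to occur in every exact filling. Changing their signs gives further Stein structures, from which we recover the surgery coefficient $v$ as a smooth invariant. In the Klein bottle case the sign has to be changed on just one sheet of a double cover. As in Akbulut--Ruberman \cite{AR}, an asymmetric hyperbolic manifold is used to pass from relative to absolute diffeomorphisms.\smallskip

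We do not classify the fillings up to symplectic deformation, and we do not decide whether an infinite exotic family with one 2-handle can be contractible.

\section{Construction}\label{sec:construction}
Let $T^2=\R^2/\Z^2$ have coordinates $q=(s,t)$, and identify its unit cotangent disk bundle with $T^2\times D^2$. The boundary $T^3$ has coordinates $(s,t,\theta)$, where $\theta\in\R/2\pi\Z$, and the contact form
\[
\lambda=\sin\theta\,ds+\cos\theta\,dt .
\]
The quotient of $T^2$ by $\sigma(s,t)=(-s,t+\frac12)$ is the Klein bottle. The induced involution of $T^2\times D^2$ acts on the boundary by $\sigma(s,t,\theta)=(-s,t+\frac12,-\theta)$.

We prove the two theorems side by side.
\begin{itemize}
\item In the \emph{torus case}, put $N=T^2\times D^2$, $\Gamma=\Z^2$ and $B=N$.
\item In the \emph{Klein bottle case}, put $N=(T^2\times D^2)/\sigma$ and $\Gamma=\Z\times\{0\}\cong\Z$. Let $B$ be $N$ with a Stein 1-handle attached, both feet lying in a small ball $\Delta\subset\partial N$ around the point $(0,\frac14,0)$.
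\end{itemize}
In both cases $B$ is a Stein domain. Denote its contact boundary by $M$. Let $a,b,\mu$ be the straight loops in $\partial N$ based at $(0,\frac14,0)$ in the directions $s,t,\theta$. In the Klein bottle case $b$ has length $\frac12$, the feet of the 1-handle are taken off these loops, and $x$ denotes a loop which runs once over the 1-handle and otherwise stays in $\Delta$. For $v=(m,n)\in\Gamma$ we write $\mu+v$ for $\mu a^mb^n$.

Let $V\subset B$ be the solid torus $\{t=0\}$, and let $F=\partial V$. Let $U\subset M$ be the complement of $\{\cos\theta<0\}$. It contains the loops $a$, $b$ and $x$.

\begin{lemma}\label{lem:twist}
For each $v=(m,n)\in\Gamma$ there is a contactomorphism $f_v$ of $M$ with the following properties.\smallskip\\
$(1)$ It is the identity on $U$, and it carries $\mu+v$ to $\mu$ in $\pi_1(M)$.\smallskip\\
$(2)$ If $n=0$, it is smoothly isotopic rel $U$ to a diffeomorphism which preserves $F$.\smallskip\\
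$(3)$ In the torus case, it preserves the homotopy class of the trivialization $\partial_\theta$ of the contact planes.
\end{lemma}
\begin{proof}
Choose a smooth function $\rho$ supported in $(\pi/2,3\pi/2)$ such that
\[
\gamma(\theta)=(\gamma_1(\theta),\gamma_2(\theta))=\int_0^\theta\rho(u)\,(\cos u,-\sin u)\,du
\]
satisfies $\gamma(2\pi)=v$. Put $f_v(q,\theta)=(q-\gamma(\theta),\theta)$. Then $f_v^*\lambda=\lambda$, and (1) holds on $T^3$. If $n=0$, we take $\rho$ with $\rho(2\pi-\theta)=\rho(\theta)$. This gives $\gamma(2\pi-\theta)=(m-\gamma_1(\theta),\gamma_2(\theta))$, so $f_v$ commutes with $\sigma$. It thus descends to the quotient, and we extend it over the boundary of the 1-handle by the identity. Scaling $\gamma_2$ to zero proves (2). The nowhere zero sections $\partial_\theta-u\gamma'(\theta)$ $(0\le u\le1)$ of $\ker\lambda$ prove (3).
\end{proof}

Let $B_v$ denote $B$ regarded as a filling of $M$ through the identification $f_v\colon M\to\partial B$, and define the filling $N_v$ of $\partial N$ in the same way. The loop $\mu+v$ is null-homotopic in $N_v$ and in $B_v$.\medskip

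We next choose a link in $M$. In the torus case let $L_a$ be the circle $a$. In the Klein bottle case let $L_a$ be a knot representing $ax^{-2}$, obtained from the circle $a$ by rerouting its arc in $\Delta$ twice over the 1-handle. In both cases $L_a\subset U-F$.

Fix a knot $K\subset S^3$ such that $(S^3,K)$ has no nontrivial diffeomorphism of finite order. Any hyperbolic knot with trivial symmetry group will do, for example $9_{32}$ \cite{HW}. In a ball in $M-(F\cup L_a)$ take an embedded annulus whose core has the knot type of $K$, and call its boundary circles $J$ and $J'$.

Let $L_b'$ be a knot disjoint from $L_a\cup J\cup J'$ which meets $F$ transversely in one point, and which represents $b$ in the torus case and $bx^{-1}$ in the Klein bottle case. We can choose it so that the exterior
\[
E=M-\nu(L_a\cup L_b'\cup J\cup J')
\]
is hyperbolic, as follows. Cut $M-\nu(L_a\cup J\cup J')$ along $F$. The result is connected and bounded by tori, and $L_b'$ becomes a proper arc. By Myers \cite[Theorem~1.1]{My}, this arc is homotopic rel endpoints to an arc whose exterior is excellent, that is, irreducible, boundary irreducible, atoroidal and anannular. We recover $E$ from this exterior by gluing two once-punctured tori in its boundary. These have negative Euler characteristic, and both they and the rest of the boundary are incompressible. So $E$ is excellent by \cite[Lemma~2.1]{My}, and hence hyperbolic by Thurston's theorem for Haken manifolds.

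Let $(e,l)$ and $(e',l')$ be positively oriented meridian--longitude pairs of $J$ and $J'$, with the longitudes given by the annulus. For an integer $k$, do surgery on $J$ and $J'$ with the slopes
\[
r=e+kl,\qquad r'=e'-kl'.
\]
This is an annulus twist (cf.\ \cite{O}). The result is diffeomorphic to $M$ by a map which is the identity outside the ball containing the annulus. Let $L_b\subset M$ be the image of $L_b'$. It is homotopic to $L_b'$, and it still meets $F$ once.

Put $L_a\cup L_b$ in Legendrian position. In the torus case, stabilize it so that both rotation numbers with respect to $\partial_\theta$ are zero. Write $S_\pm$ for positive and negative stabilization. Choose $i,j\geq1$, and apply $(S_+S_-)^i$ to the first component and $(S_+S_-)^j$ to the second. Call the result $\Lambda=\Lambda_a\cup\Lambda_b$. Let $Z$ be the cobordism obtained from $M\times[0,1]$ by attaching Weinstein 2-handles along $\Lambda$, and let $(Y,\xi)$ be its upper boundary. Define
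\[
W_v=B_v\cup_M Z\qquad(v\in\Gamma).
\]
In other words, $W_v$ is $B$ with 2-handles attached along $f_v(\Lambda)$ with contact framing $-1$. By Eliashberg \cite{E1}, it is a Stein filling of $(Y,\xi)$.

\begin{lemma}\label{lem:asym}
The integers $k,i,j$ can be chosen so that $Y$ is hyperbolic and every self-diffeomorphism of $Y$ is isotopic to the identity.
\end{lemma}
\begin{proof}
The manifold $Y$ is the Dehn filling of $E$ along $r,r'$ and two further slopes $r_a,r_b$. For fixed $k$, the slope $r_a$ takes infinitely many values as $i$ varies, and so does $r_b$ as $j$ varies. By Thurston's Dehn filling theorem \cite{T}, if we avoid finitely many slopes on each boundary torus, then $Y$ is hyperbolic and the four cores are its four shortest primitive closed geodesics.

Let $G$ be the isometry group of $E$, which is finite. Suppose that $g\in G$ satisfies $g(e+kl)=\epsilon(e'-kl')$ for two values of $k$ and the same sign $\epsilon$. Then $g(e)=\epsilon e'$ and $g(l)=-\epsilon l'$, so $g$ reverses orientation. We may therefore choose $k$ so that no orientation preserving element of $G$ carries $r$ to $r'$. An orientation reversing element of $G$ fixes at most two slopes on each torus. Choose $i$ so that $r_a$ is fixed by no such element and is not in the $G$-orbit of $r$ or $r'$. Then choose $j$ so that $r_b$ is not in the $G$-orbit of $r$, $r'$ or $r_a$.

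With these choices, an element of $G$ which permutes the four slopes fixes $r_a$ and $r_b$. It therefore preserves orientation, and so it fixes $r$ and $r'$ too. An element of finite order in $SL_2(\Z)$ which fixes a slope is $\pm1$. Hence such an isometry acts by $\pm1$ on the first homology of each boundary torus.

Now let $\phi$ be an isometry of $Y$. It has finite order, and it preserves the complement $E$ of thin tubes around the cores. By Mostow--Prasad rigidity, $\phi|_E$ is homotopic to an element of $G$ which permutes the four slopes. So $\phi$ acts on each flat boundary torus by a map of the form $y\mapsto\pm y+c$, and it extends periodically over any Dehn filling. In particular $\phi|_E$ extends to a periodic diffeomorphism of
\[
M-\nu(J)=M\,\#\,(S^3-\nu(K)).
\]
By the equivariant sphere theorem \cite{MSY}, there is an invariant family of spheres which cuts this manifold into punctured irreducible pieces. The piece containing the boundary torus is invariant, and it is a punctured copy of $S^3-\nu(K)$. The action on it extends over the missing balls and over $\nu(K)$, so it is trivial by the choice of $K$. Thus $\phi$ is the identity on an open set, and hence on $Y$.

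Finally, every self-diffeomorphism of a closed hyperbolic 3-manifold is isotopic to an isometry \cite{GMT}.
\end{proof}

We fix such $k,i,j$ for the rest of the paper.

\begin{lemma}\label{lem:handles}
$(1)$ In the torus case, $W_v$ is simply connected, $b_2(W_v)=1$, and the intersection form is zero.\smallskip\\
$(2)$ In the Klein bottle case, $W_v$ is a rational homology ball with $\pi_1(W_v)=\langle x\mid x^4\rangle$. It is diffeomorphic to $S^1\times D^3$ with one $2$-handle attached.
\end{lemma}
\begin{proof}
Since $f_v$ fixes $a$, $b$ and $x$, it does not change the free homotopy classes of $\Lambda_a$ and $\Lambda_b$. In the torus case the 2-handles kill the basis $a,b$ of $\pi_1(T^2)$, and $H_2(W_v)\cong\Z$ is generated by the zero section. This proves (1). In the Klein bottle case $\chi(W_v)=1$, there are no 3-handles, and
\[
\pi_1(W_v)=\langle a,b,x\mid bab^{-1}a,\ ax^{-2},\ bx^{-1}\rangle=\langle x\mid x^4\rangle .
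\]
So $W_v$ is a rational homology ball.

It remains to count handles. By Lemma~\ref{lem:twist}(2), the link $f_v(\Lambda)$ is smoothly isotopic to $L_a\cup L$ for a knot $L$ which meets $F$ transversely in one point. Let $B'$ be $B$ cut along $V$. It is $S^1\times[0,\frac12]\times D^2$ with a 1-handle attached, where $S^1$ is the $s$-circle. Write the solid torus $V$ as the union of a ball $V_0$ and a 3-dimensional 1-handle $V_1$ which misses the point $L\cap F$. Then $B=B'\cup(V\times[0,1])$ is obtained from $B'$ by attaching the 1-handle $V_0\times[0,1]$ and the 2-handle $V_1\times[0,1]$. The link misses this 2-handle, and $L_a$ misses all of $V\times[0,1]$.

We can therefore build $W_v$ from $B'$ in the following order. First attach the 2-handle along $L_a$. This knot meets the belt sphere $\{s=\frac12\}\cap\partial B'$ once, so the result is $S^1\times D^3$. Next attach $V_0\times[0,1]$ and the 2-handle along $L$. These cancel, because $L$ runs once over $V_0\times[0,1]$. Only the 2-handle $V_1\times[0,1]$ is left.
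\end{proof}

\section{Homeomorphism types}\label{sec:homeo}

\begin{lemma}\label{lem:homeo torus}
In the torus case, the $W_v$ are all homeomorphic.
\end{lemma}
\begin{proof}
Along a contact type boundary, the complex determinant of the tangent bundle is identified with the contact plane field. The trivialization $\partial_\theta$ extends over $T^2\times D^2$ as a constant trivialization of the determinant. By Lemma~\ref{lem:twist}(3), it extends over every $B_v$. It also extends over $Z$, since the obstruction on a Weinstein 2-handle is the rotation number of the attaching circle \cite[Proposition~2.3]{Go}. Hence the $W_v$ have spin structures which all agree on $Y$.

Now apply the following special case of Boyer's theorem \cite[Theorem~0.7 and Proposition~0.8]{B}. Let $W$ and $W'$ be compact simply connected smooth 4-manifolds with the same oriented boundary $Y$, with $b_2=1$ and zero intersection form. If $W\cup_Y-W'$ is spin, then the identity of $Y$ extends to a homeomorphism $W\to W'$.
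\end{proof}

For the Klein bottle case we follow the method of Hambleton and Kreck \cite{HK}, who compare fundamental classes in a common Postnikov stage.

\begin{lemma}\label{lem:homeo klein}
In the Klein bottle case, the $W_v$ fall into finitely many homeomorphism types.
\end{lemma}
\begin{proof}
Put $\pi=\Z/4$. By Lemma~\ref{lem:handles}, each $W_v$ is homotopy equivalent to the complex $S^1\cup_4e^2$. Let $P$ be the second Postnikov stage of this complex, and choose 3-connected maps $c_v\colon W_v\to P$. The module $\Pi=\pi_2(P)$ is the augmentation ideal of $\Z[\pi]$, so $\Pi\otimes\Q$ is the sum of the sign representation and $\Q(\sqrt{-1})$. Thus $\Pi$ has only four primitive invariant sublattices, and each has a finite group of $\pi$-automorphisms.

We shall divide $\Gamma$ into finitely many classes several times, each time restricting to one class. First, we may assume that the surjection $\pi_1(Y)\to\pi$ induced by $c_v$ is independent of $v$. In this proof a tilde denotes the corresponding $\pi$-cover.\smallskip

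\emph{Step 1. The boundary map.} Two lifts to $P$ of the map $Y\to K(\pi,1)$ differ by an element of the finitely generated group $H^2(Y;\Pi)$. By transfer, this element is determined up to torsion by the two induced maps $H_2(\widetilde Y)\to H_2(\widetilde P)=\Pi$. Since $\widetilde W_v$ is simply connected, $H_3(\widetilde W_v,\widetilde Y)=0$ and $H_2(\widetilde W_v,\widetilde Y)$ is free. So $c_v|_Y$ induces an equivariant isomorphism of $H_2(\widetilde Y)$ onto a primitive sublattice of $\Pi$. There are finitely many such isomorphisms. After homotopies of the $c_v$, we may thus assume that $c_v|_Y$ is a fixed map $\iota$, which we treat as an inclusion. Put $R=\iota_*H_2(\widetilde Y;\Q)\subset\Pi\otimes\Q$.\smallskip

\emph{Step 2. The fundamental class.} Let $z_v=(c_v)_*[W_v]\in H_4(P,Y)$. By Poincar\'e duality in $\widetilde W_v$, cap product with the transfer of $z_v$ is an equivariant isomorphism $H^2(\widetilde P,\widetilde Y)\to\Pi$. There are finitely many of these, so we may assume that it is independent of $v$. A difference $z_v-z_{v'}$ lies in $H_4(P)\subset H_4(P,Y)$. Its transfer is an invariant element of
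\[
H_4(\widetilde P;\Q)=\operatorname{Sym}^2(\Pi\otimes\Q).
\]
As a bilinear form on $H^2(\widetilde P;\Q)$, it vanishes whenever one argument restricts to zero on $\widetilde Y$. It therefore lies in $\operatorname{Sym}^2(R)$.

A class $w\in H^1(Y;\Pi)$ defines a self-homotopy of $\iota$, that is, a map $Y\times S^1\to P$. Let $\delta(w)\in H_4(P)$ be the class of this map. Then $\delta$ is a homomorphism, and inserting the homotopy in a collar of $Y$ changes $z_v$ by $\pm\delta(w)$. The transfer of $\delta(w)$ is the form
\[
(u,u')\longmapsto\pm\bigl\langle \iota^*u\cup w(u')+\iota^*u'\cup w(u),\,[\widetilde Y]\bigr\rangle,
\]
where $w$ is viewed as an equivariant map $H^2(\widetilde P;\Q)\to H^1(\widetilde Y;\Q)\cong R$. In other words, $H^1(Y;\Pi)\otimes\Q=(R\otimes\Pi)^\pi$, and $\delta$ is symmetrization up to a nonzero factor. So the rational image of $\delta$ contains $\operatorname{Sym}^2(R)^\pi$. The differences $z_v-z_{v'}$ are thus torsion in the finitely generated group $H_4(P)/\operatorname{im}\delta$. Dividing $\Gamma$ once more and modifying the $c_v$ in a collar, we may assume that $z_v$ is independent of $v$.\smallskip

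\emph{Step 3. A homotopy equivalence.} Treat $c_{v'}$ as an inclusion $W_{v'}\subset P$. This pair is 3-connected. So the only obstruction to deforming $c_v$ into $W_{v'}$ rel $Y$ lies in
\[
H^4\bigl(W_v,Y;\pi_4(P,W_{v'})\bigr)\cong H_4(P,W_{v'}),
\]
where the isomorphism comes from duality and the Hurewicz theorem. The obstruction is the image of $z_v$. It vanishes, because $z_v=z_{v'}$ comes from $H_4(W_{v'},Y)$. We obtain a map $W_v\to W_{v'}$ which is the identity on $Y$ and an isomorphism on $\pi_1$ and $\pi_2$. It is a homotopy equivalence, since both spaces have the homotopy type of 2-complexes.\smallskip

\emph{Step 4. Surgery.} The topological surgery sequence is exact for 4-manifolds with finite fundamental group \cite[Chapter~11]{FQ}. We have $\operatorname{Wh}(\pi)=0$, and $L_5(\Z[\pi])$ is finite \cite{Wl}. The normal invariants of $W_{v'}$ rel boundary form the group $H^2(W_{v'},Y;\Z/2)\oplus\Z$, and the signature obstruction detects the summand $\Z$. So the structure set of $W_{v'}$ rel boundary is finite, and the lemma follows.
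\end{proof}

\section{Detecting smooth structures}\label{sec:detect}
We use the following relative form of the theorem of Lisca and Mati\'c \cite{LM}. For a symplectic 4-manifold $W$, write $\mathcal L_W=(\det_{\mathbb C}TW)^{\otimes2}$. If $W$ fills a contact structure $\eta$, then $\mathcal L_W|_{\partial W}=\eta^{\otimes2}$.

\begin{lemma}[Kronheimer--Mrowka \cite{KM}]\label{lem:KM}
Let $W$ and $W'$ be exact fillings of the same connected contact $3$-manifold, with contact structure $\eta$. Suppose that a diffeomorphism $\phi\colon W\to W'$ is the identity on the boundary. Then $\phi^*c_1(W')=c_1(W)$, and a trivialization of $\eta^{\otimes2}$ extends to $\mathcal L_W$ if and only if it extends to $\mathcal L_{W'}$.
\end{lemma}
\begin{proof}
Let $\omega$ and $\omega'$ be the symplectic forms. Then $\omega$ and $\phi^*\omega'$ define spin$^c$ structures $\mathfrak s$ and $\mathfrak s'$ on $W$, each identified along the boundary with the one defined by $\eta$. By \cite[Theorem~1.1]{KM}, the monopole invariant of $(W,\eta)$ is nonzero on $\mathfrak s'$. By the same theorem, any $\mathfrak t$ on which this invariant is nonzero satisfies $[\omega]\cup(\mathfrak t-\mathfrak s)\geq0$, with equality only if $\mathfrak t=\mathfrak s$ rel boundary. Since $[\omega]=0$, we get $\mathfrak s'=\mathfrak s$ rel boundary. Now take determinant lines.
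\end{proof}

\begin{proposition}\label{prop:distinct}
In both cases, if $W_v$ is diffeomorphic to $W_{v'}$, then $v=v'$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:asym}, we may assume that the diffeomorphism is the identity on $Y$.

In the Klein bottle case, let $\widehat W_v$ be the connected double cover of $W_v$, and use a hat for the preimage of any subset. The cover is defined by $a,\mu\mapsto0$ and $b,x\mapsto1$ in $\Z/2$. Hence $\widehat M$, $\widehat Z$ and $\widehat Y$ do not depend on $v$, and $\widehat B$ is $T^2\times D^2$ with two 1-handles attached. The manifold $\widehat Y$ is connected, because $\pi_1(Y)\to\pi_1(W_v)$ is onto. In the torus case, let the hat mean nothing. In both cases we get a diffeomorphism $\widehat W_v\to\widehat W_{v'}$ which is the identity on $\widehat Y$.

Fix a component $\Lambda_1$ of $\widehat\Lambda$. Replace one of its negative stabilizations by a positive one, and leave the other components alone. This does not change the framed isotopy class of the link. So $\widehat Z$ has two Weinstein structures which agree near $\widehat M$, namely the original one $\omega_0$ and the new one $\omega_1$. For each $\epsilon\in\{0,1\}$, the structure $\omega_\epsilon$ makes $\widehat W_v$ and $\widehat W_{v'}$ into exact fillings of one contact structure on $\widehat Y$.

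We claim that $\mathcal L$ is trivial on $\widehat W_v$ for both structures. Indeed, $\chi(\widehat W_v)=2$ and $H_1(\widehat W_v)$ is $0$ or $\Z/2$, so $b_2(\widehat W_v)=1$. The zero section of $T^2\times D^2$ spans $H_2(\widehat W_v;\Q)$, since only 1- and 2-handles have been attached. The class $c_1$ vanishes on the zero section. Therefore $c_1$ is torsion, and $2c_1=0$.

Let $\tau_\epsilon$ be a trivialization of $\mathcal L$ over $(\widehat W_v,\omega_\epsilon)$. By Lemma~\ref{lem:KM}, its restriction to $\widehat Y$ extends to a trivialization $\tau'_\epsilon$ over $(\widehat W_{v'},\omega_\epsilon)$. The cobordism $\widehat Z$ is built on $\widehat Y$ with 2-handles only, so $H^1(\widehat Z)\to H^1(\widehat Y)$ is injective. Hence $\tau_\epsilon$ and $\tau_\epsilon'$ are homotopic over $\widehat Z$, and in particular over $\widehat M$. The differences
\[
h=[\tau_1/\tau_0]=[\tau_1'/\tau_0']\in H^1(\widehat M;\Z)
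\]
thus agree. The first expression extends $h$ over $\widehat B_v$, and the second extends it over $\widehat B_{v'}$. It follows that
\begin{equation}\label{eq:h}
h(\mu+v)=h(\mu+v')=0 .
\end{equation}

A trivialization of $\mathcal L$ extends over a Weinstein 2-handle exactly when the square of the tangent vector of the attaching circle has winding number zero with respect to it (cf.\ \cite[Proposition~2.3]{Go}). We changed the rotation number of $\Lambda_1$ by $2$. Therefore $h(\Lambda_1)=\pm4$, and $h$ vanishes on the other components of $\widehat\Lambda$.

Write $v=(m,n)$ and $v'=(m',n')$. In the torus case, the choice $\Lambda_1=\Lambda_a$ gives $h(a)=\pm4$ and $h(b)=0$, so \eqref{eq:h} gives $m=m'$. The choice $\Lambda_1=\Lambda_b$ gives $n=n'$.

In the Klein bottle case, $\Lambda_a$ represents $ax^{-2}$, so it has two lifts $\Lambda_1$ and $\Lambda_2$. Let $y\in H_1(\widehat M)$ be the class of the full preimage of the loop $x$. The deck transformation fixes $y$ and reverses the $s$-circle $a$. So the two lifts represent $a-y$ and $-a-y$, and
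\[
2h(a)=\pm\bigl(h(\Lambda_1)-h(\Lambda_2)\bigr)=\pm4 .
\]
Since $n=n'=0$, equation \eqref{eq:h} again gives $v=v'$.
\end{proof}

\section{Classifying the fillings}\label{sec:classify}
It remains to show that there are no other exact fillings. We need four known results.\smallskip

\noindent(a) (Christian--Menke \cite[Theorem~1.3]{CM}.) Let $M_1$ be obtained from a closed contact 3-manifold $M_0$ by Legendrian surgery on a knot of the form $S_+S_-(L)$. Then every exact filling of $M_1$ is obtained from an exact filling of $M_0$ by attaching a Weinstein 2-handle along $S_+S_-(L)$.\smallskip

\noindent(b) (Eliashberg \cite{E2}; see also \cite[Chapter~16]{CE} and \cite{GNW}.) Let $M_1$ be obtained from a closed contact 3-manifold $M_0$ by a contact surgery of index one. Then every exact filling of $M_1$ is obtained from an exact filling of $M_0$ by attaching the corresponding Weinstein 1-handle.\smallskip

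\noindent(c) (Wendl \cite{We}.) Every exact filling of $(T^3,\ker\lambda)$ is diffeomorphic to $T^2\times D^2$.\smallskip

\noindent(d) (Li--Ozbagci \cite{LO}.) Every exact filling of the unit cotangent bundle of the Klein bottle is s-cobordant rel boundary to the cotangent disk bundle, for some identification of the boundaries.\smallskip

We first improve (d) to a diffeomorphism, and determine the possible boundary identifications in (c) and (d). The torus case of the next proposition is essentially contained in \cite{We} and \cite{EP}.

\begin{proposition}\label{prop:base}
In both cases, every exact filling $X$ of $\partial N$ is diffeomorphic rel boundary to $N_v$ for some $v\in\Gamma$.
\end{proposition}
\begin{proof}
We write the proof for the Klein bottle. For the torus, put $\widehat X=X$ and ignore the involution.

After rescaling and adding a collar, the Liouville form of $X$ restricts to $\lambda$. By (d), the restriction $H^1(X;\Z)\to H^1(\partial N;\Z)\cong\Z$ is an isomorphism. The double cover $T^3\to\partial N$ is defined by the generator modulo 2, so it extends to a double cover $\widehat X\to X$. Then $\widehat X$ is an exact filling of $T^3$, and $\chi(\widehat X)=0$ by (c).

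Give $S^2\times S^2$ cylindrical coordinates $(s,p_1)$ and $(t,p_2)$, where $|p_1|,|p_2|\le2$, and the symplectic form $dp_1\wedge ds+dp_2\wedge dt$. It contains $T^2\times D^2=\{p_1^2+p_2^2\le1\}$, and $\sigma$ extends to it by
\[
\sigma(s,p_1,t,p_2)=(-s,-p_1,t+\tfrac12,p_2).
\]
Let $D$ be the union of the four spheres $A_1^\pm=\{p_1=\pm2\}$ and $A_2^\pm=\{p_2=\pm2\}$. Replace $T^2\times D^2$ by $\widehat X$. We get a closed symplectic manifold $C\supset D$ with a symplectic involution, still called $\sigma$. Smoothing $A_1^+\cup A_2^+$ gives a symplectic sphere of square $2$, so $C$ is a rational surface by McDuff \cite{Mc}. Since $\chi(C)=4$, the classes $A_1=[A_1^+]$ and $A_2=[A_2^+]$ form a basis of $H_2(C)$. Intersection numbers show that $[A_1^-]=A_1$ and $[A_2^-]=A_2$.

Choose a $\sigma$-invariant compatible almost complex structure on $C$ which is the product structure near $D$. The classes $A_1$ and $A_2$ have the same area. This is the least positive area of any class, so no bubbling occurs. By Gromov \cite[2.4.A$_1$]{Gr} (see also \cite[Section~9.4]{MS}), the holomorphic spheres in each of the two classes foliate $C$, the leaf spaces $\mathcal M_1$ and $\mathcal M_2$ are 2-spheres, and the map $C\to\mathcal M_1\times\mathcal M_2$ is a diffeomorphism.

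The involution preserves each foliation, so it acts on $\mathcal M_1\times\mathcal M_2$ as a product. The space $\mathcal M_1$ is identified equivariantly with the invariant sphere $A_2^+$, on which the action is the standard one. The action on $\mathcal M_2$ preserves orientation, fixes the leaves $A_2^\pm$, and moves the nearby leaves. It is therefore smoothly conjugate to the half turn fixing these two points. We obtain an equivariant diffeomorphism
\[
\Phi\colon C\to S^2\times S^2
\]
which carries each of the four spheres of $D$ to itself.

We now remove neighborhoods of $D$. Near $D\subset C$, consider the invariant functions $\psi=(4-p_1^2)(4-p_2^2)$ and $\psi'=\psi\circ\Phi$. Around a point of $D$, choose complex coordinates $(z,w)$ in which $D$ is $\{z=0\}$ or $\{zw=0\}$, and take the radial vector field of $z$ or of $(z,w)$, respectively. Each of $\psi$ and $\psi'$ is a positive function times a product of factors $|g|^2$, one for each branch of $D$, where $g$ is a complex valued function which cuts out that branch transversely. Hence, close to the point and off $D$, the derivatives of $\log\psi$ and $\log\psi'$ along the field exceed $1$. A partition of unity and averaging give an invariant vector field with this property in a neighborhood of $D$. For small $\varepsilon>0$, its flow lines give an equivariant isotopy from $\{\psi\le\varepsilon\}$ to $\{\psi'\le\varepsilon\}$. The complement of $\{\psi<\varepsilon\}$ is $\widehat X$ with an invariant collar attached. The complement of $\{\psi'<\varepsilon\}$ is carried by $\Phi$ to $T^2\times D^2$ with an invariant collar attached. Taking quotients, we conclude that $X$ is diffeomorphic to $N$.

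Next we find the boundary identification. By means of $\Phi$, the group $\pi_1(\widehat X)=\pi_1(C-D)$ is free abelian on the meridians of $A_1^+$ and $A_2^+$. These are the $s$-circle and the $t$-circle. So the kernel of $\pi_1(T^3)\to\pi_1(\widehat X)$ is generated by $\mu+v$ for some $v=(m,n)\in\Z^2$. This kernel is invariant under $\sigma$, which sends $\mu+(m,n)$ to $-\mu+(-m,n)$. In the Klein bottle case this forces $n=0$. Thus $v\in\Gamma$, and the maps from $\pi_1(\partial N)$ to $\pi_1(X)$ and to $\pi_1(N_v)$ have the same kernel.

It now suffices to show that a diffeomorphism of $\partial N$ which preserves the subgroup $\langle\mu\rangle$ extends over $N$. The manifold $\partial N$ is flat and Haken. By the theorems of Bieberbach and Waldhausen \cite{Wa}, the diffeomorphism is isotopic to an affine one. An affine map which preserves $\langle\mu\rangle$ has the local form
\[
(q,\theta)\mapsto(\alpha(q),\pm\theta+\beta(q)),
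\]
and so it extends radially over the disk fibers.
\end{proof}

\begin{corollary}\label{cor:all}
In both cases, every exact filling of $(Y,\xi)$ is diffeomorphic to some $W_v$.
\end{corollary}
\begin{proof}
Each component of $\Lambda$ has the form $S_+S_-(L)$ in the complement of the other. By two applications of (a), an exact filling of $(Y,\xi)$ has the form $X'\cup_MZ$ for an exact filling $X'$ of $M$. In the torus case $M=\partial N$. In the Klein bottle case, (b) shows that $X'$ is an exact filling of $\partial N$ with a 1-handle attached inside $\Delta$, where every $f_v$ is the identity. In both cases Proposition~\ref{prop:base} shows that $X'$ is diffeomorphic rel boundary to some $B_v$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:torus} and \ref{thm:klein}]
Use the torus case for the first theorem and the Klein bottle case for the second. The manifold $Y$ is hyperbolic by Lemma~\ref{lem:asym}. Part (1) of each theorem follows from Corollary~\ref{cor:all} and Proposition~\ref{prop:distinct}. The other parts are Lemmas~\ref{lem:handles}, \ref{lem:homeo torus} and \ref{lem:homeo klein}. In the Klein bottle case $Y$ bounds a rational homology ball, so it is a rational homology sphere.
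\end{proof}

\begin{remark}
$(1)$ Theorem~\ref{thm:torus} has a version in the setting of \cite{AY}, with $b_2=2$ and $Y$ an integral homology sphere. Before choosing $L_b'$, add to the link a knot $L_c$ which is parallel to $\mu$ and disjoint from $F$. Stabilize it in the same way as the other two, and choose its slope in Lemma~\ref{lem:asym} outside the $G$-orbits of the other slopes. The proof of Corollary~\ref{cor:all} is unchanged. For $v=(m,n)$, the group $H_2(W_v)$ has a basis consisting of the zero section and a dual class, which runs $m$, $n$ and $1$ times over the handles on $\Lambda_a$, $\Lambda_b$ and $\Lambda_c$. The $W_v$ are spin with unimodular intersection form of rank two, so they are homeomorphic by Freedman's theorem \cite{FQ}. Changing one stabilization on $\Lambda_a$, on $\Lambda_b$ or on $\Lambda_c$ gives Stein structures with Chern classes $m\kappa$, $n\kappa$ and $\kappa$, where $\kappa\neq0$. By Lemmas~\ref{lem:asym} and \ref{lem:KM}, the diffeomorphism type of $W_v$ again determines $v$.\medskip\\
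$(2)$ At least two homeomorphism types occur in Theorem~\ref{thm:klein}. Every homeomorphism of $Y$ is homotopic to the identity, so the kernel of $\pi_1(Y)\to\pi_1(W_v)$ is a topological invariant of $W_v$. The group $\pi_1(Y)$ surjects onto $\pi_1(Z)$, and for $v=(m,0)$ the element $\mu\in\pi_1(Z)$ maps to $x^{-2m}$. Hence the kernel detects the parity of $m$. We do not know whether there are exactly two types.\medskip\\
$(3)$ The zero section of $N$ stays nonzero in homology with $\Z/2$ coefficients when 1- and 2-handles are attached. This is why the construction gives no contractible examples.
\end{remark}

\end{document}
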